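# Canonicity is as hard as second-order logic: a solution to Fine's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fine asked in 1975 whether a modal logic that is valid in its canonical frame over countably many variables must be valid in all its canonical frames. We show that it need not be, even if it is a finitely axiomatizable extension of S4. The same holds for superintuitionistic logics. The cardinals at which canonicity of a finitely axiomatizable logic can first fail are exactly the least sizes of infinite models of existential third-order sentences. Consequently, deciding canonicity is equivalent to deciding validity in full second-order logic, and the canonicity of a single axiom can be independent of ZFC.

## 1. Introduction

We work in ZFC. The letter $\kappa$ denotes an infinite cardinal, and modal logics are normal and unimodal.

A variety is *$\kappa$-canonical* if it contains the canonical extension $A^\delta$ of each of its members $A$ of size at most $\kappa$. It is *canonical* if this holds for every $\kappa$. A modal or superintuitionistic logic is $\kappa$-canonical if its variety is, or equivalently if it is valid in its canonical frame over $\kappa$ variables. Write $\mathrm{nc}(L)$ for the least $\kappa$ such that the logic or variety $L$ is not $\kappa$-canonical, and put $\mathrm{nc}(L)=\infty$ if $L$ is canonical.

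### Previous results

Sahlqvist theory, including the algorithm ALBA of Conradie and Palmigiano [CP], gives broad sufficient conditions for canonicity. The following was known about the property itself.

* Fine [F] proved that a logic determined by an elementary class of frames is canonical. He asked whether the converse holds, and whether every $\aleph_0$-canonical logic is canonical.
* Goldblatt, Hodkinson and Venema [GHV1, GHV2] refuted the converse, with examples that include extensions of K4. I know of no earlier counterexample that is finitely axiomatizable, or that is superintuitionistic.
* The second question has remained open [G, GH]. Goldblatt and Hodkinson [GH] answered it positively for logics of finite achronal width. They observed that, for some $\kappa$, every $\kappa$-canonical logic is canonical, and asked whether the least such $\kappa$ is $\aleph_0$ or something larger.
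* Canonicity is undecidable (see [CC]).

### New results

A *two-sorted sentence* is a first-order sentence with point variables $x$ and set variables $X$. Its atomic formulas are $x=y$, $x\in X$, and $R_i(\bar v)$, where the extra symbols $R_i$ have positive arity and may take arguments of both sorts. In a *full model* of size $|D|$, points range over $D$, sets range over all of $\mathcal P(D)$, and the $R_i$ are arbitrary. Having a full model on $D$ is thus an existential third-order property of $D$. Let $\mathrm m(\sigma)$ be the least size of an infinite full model of $\sigma$, or $\infty$ if there is none.

**Theorem 1.**

(a) From a two-sorted sentence $\sigma$ one can compute modal formulas $\varphi,\varphi'$ and an intuitionistic formula $\chi$ such that
$$\mathrm{nc}(\mathsf K\oplus\varphi)=\mathrm{nc}(\mathsf{S4}\oplus\varphi')=\mathrm{nc}(\mathsf{IPC}+\chi)=\mathrm m(\sigma).$$

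(b) From a finite axiomatization of a modal or superintuitionistic logic $L$ one can compute a two-sorted sentence $\sigma$ with $\mathrm m(\sigma)=\mathrm{nc}(L)$.

Let $\ell$ be the Löwenheim number of second-order logic: the least cardinal such that every satisfiable second-order sentence has a model of size at most $\ell$. Define $\ell_\omega$ in the same way for countable second-order theories.

**Theorem 2.** Each of the following holds for modal logics, for extensions of S4, and for superintuitionistic logics.

1. Some finitely axiomatizable logic is $\aleph_0$-canonical but not $\aleph_1$-canonical.
2. The least $\kappa$ such that every $\kappa$-canonical logic is canonical is $\ell_\omega$. For finitely axiomatizable logics it is $\ell$.
3. The set of formulas that axiomatize canonical logics is many-one equivalent to the set of valid second-order sentences. The corresponding set for $\aleph_0$-canonicity is $\Pi^2_1$-complete.
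4. There is a formula whose logic is canonical iff the continuum hypothesis fails. There is another whose logic is canonical iff no measurable cardinal exists.
5. Some finitely axiomatizable canonical logic is not determined by any elementary class of frames.

Item 1 answers Fine's question, and item 2 identifies the cardinal of Goldblatt and Hodkinson. Second-order validity is $\Pi_2$-complete in the Lévy hierarchy and is not definable in arithmetic of any finite order [V]. So item 3 rules out any algorithmic, or even arithmetical, characterization of canonicity. Corollary 8 draws the same conclusion in the setting of [CP].

### Method

Thomason [Th] reduced second-order logic to modal consequence over arbitrary Kripke frames. Canonicity concerns only ultrafilter frames, which are compact, so it needs a different mechanism.

Elements of a canonical extension behave like unions of types in a saturated model. We impose on such a union $P$ a first-order condition modelled on the standardization principle of nonstandard analysis [N]. This condition forces a dichotomy: either all the predicates involved already belong to the original algebra, or $P$ is small. In the second case saturation supplies every subset of $P$.

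Section 3 carries this out for relation algebras. Sections 4 and 5 transfer the result to one diamond, to S4, and to intuitionistic logic.

## 2. Standard facts

For a Boolean algebra with operators (BAO) $A$, let $A_+$ be its ultrafilter frame with the Stone topology. We identify $A$ with the clopen subsets of $A_+$, and $A^\delta$ with the algebra of all subsets. For $e\in A$, the Boolean algebra $A{\restriction}e=\{a:a\le e\}$ has canonical extension $\mathcal P(e)$. We use the following facts [JT, BRV, CZ].

**(F1) Duality.** The ultrafilter frames of modal algebras are the *descriptive frames*: Stone spaces with a relation such that successor sets of points are closed and $\Diamond$ preserves clopen sets. Predecessor sets of points are then closed too. Closed generated subframes correspond to quotient algebras. In a descriptive S4-frame every point sees a final cluster, and final clusters are closed.

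**(F2) Preservation.** Canonical extension of operators between Boolean algebras commutes with composition, and takes Boolean embeddings to Boolean embeddings. Call a term *positive* if it is built from variables and elements of $A$ using $\wedge$, $\vee$ and the operators. Its term function on $A^\delta$ is the canonical extension of its term function on $A$. Hence inequalities between positive terms pass from $A$ to $A^\delta$. So do Sahlqvist formulas and the axioms of relation algebras.

**(F3) Heyting algebras.** Let $T$ be the Gödel translation. The prime filter spaces of Heyting algebras are the partially ordered descriptive frames, and a Heyting algebra $H$ is recovered as the clopen upsets of its space. The modal algebra of all clopen sets validates $\mathsf{Grz}$, and it validates $T\chi$ iff $H$ validates $\chi$. A poset validates $\chi$ iff it validates $T\chi$. Posets without infinite ascending chains validate $\mathsf{Grz}$.

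**(F4) Blok–Esakia.** If $\Lambda\supseteq\mathsf{S4}$ and $J=\{\chi:T\chi\in\Lambda\}$, then $\mathsf{Grz}\oplus\Lambda=\mathsf{Grz}\oplus T[J]$. For every set $\Delta$ of intuitionistic formulas, $T\chi\in\mathsf{Grz}\oplus T[\Delta]$ iff $\chi\in\mathsf{IPC}+\Delta$.

## 3. The main construction

### 3.1 Pairing algebras

Let $\mathrm{Re}(M)$ be the algebra of all binary relations on $M$, with the Boolean operations, composition $;$, converse ${}^\smile$ and identity $1'$. A *pairing algebra* is a relation algebra with constants $\mathsf l,\mathsf r,\mathsf e$ satisfying
$$\mathsf l^\smile;\mathsf l\le 1',\qquad \mathsf r^\smile;\mathsf r\le 1',\qquad \mathsf l^\smile;\mathsf r=1,\qquad(\mathsf l;\mathsf l^\smile)\wedge(\mathsf r;\mathsf r^\smile)=1'.$$
These equations have no variables, so pairing algebras form a finitely axiomatized canonical variety.

We use Tarski's theorem on quasi-projections [TG, Theorem 8.4(iii)]: *a relation algebra with elements satisfying the first three conditions embeds in a product of algebras $\mathrm{Re}(M)$.*

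In $\mathrm{Re}(M)$ the four equations say that $\mathsf l,\mathsf r$ are the projections of a bijection $\langle\cdot,\cdot\rangle:M^2\to M$. Iterating it gives a bijective coding $\langle x_1,\dots,x_n\rangle$ of $M^n$ for each $n\ge1$. The projections $\pi_1,\dots,\pi_n$ of this coding are denoted by terms. We write $x\mathrel\varepsilon b$ for $(x,b)\in\mathsf e$, and call $x$ a *member* of $b$.

The following translation is also due to Tarski.

**Lemma 3.** From a first-order sentence $\theta$ in the binary symbols $\mathsf l,\mathsf r,\mathsf e,z_0,z_1,\dots$ one can compute a term $t_\theta(\bar z)$ whose value in any pairing algebra $\mathrm{Re}(M)$ is $M^2$ if $\theta$ holds and $\varnothing$ otherwise. For a formula $\theta(x)$ there is a term whose value contains $(x,x)$ iff $\theta(x)$ holds.

*Proof.* Suppose all variables are among $v_1,\dots,v_n$. Treat equality as $1'$, translate Boolean connectives by themselves, and put
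$$t_{R(v_i,v_j)}=((\pi_i;R)\wedge\pi_j);1,\qquad t_{\exists v_i\theta}=\Big(\bigwedge_{j\ne i}\pi_j;\pi_j^\smile\Big);t_\theta .$$
By induction, $t_\theta$ denotes $\{(w,w'):\theta(\pi_1w,\dots,\pi_nw)\}$. For a formula with the single free variable $v_1$, use $\pi_1^\smile;t_\theta$. ∎

Let $A$ be a pairing algebra with $|A|\le\kappa$, and put $\lambda=(2^\kappa)^+$. A *model of $A$* is a homomorphism $h:A\to\mathrm{Re}(M)$ with $M\neq\varnothing$, the constants of $\mathrm{Re}(M)$ being the images of those of $A$. We regard $M$ as a first-order structure with a relation $h(a)$ for each $a\in A$. Call the model *saturated* if this structure is $\lambda$-saturated. Put
$$\mathrm{tp}(x,y)=\{a:(x,y)\in h(a)\}\in A_+,\qquad \mathrm{tp}(x)=\mathrm{tp}(x,x),\qquad [a]=\{x:a\in \mathrm{tp}(x)\}.$$

The next lemma is the familiar saturation argument of Monk and Fine.

**Lemma 4.**

(a) Every $u\in A_+$ equals $\mathrm{tp}(x,y)$ for some pair in some saturated model of $A$.

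(b) In a saturated model, $\hat h(Z)=\{(x,y):\mathrm{tp}(x,y)\in Z\}$ defines a homomorphism $\hat h:A^\delta\to\mathrm{Re}(M)$.

*Proof.* (a) The models of $A$ form an elementary class. By Tarski's theorem, each nonzero $a$ is nonempty in some model. Since $u$ is closed under meets, compactness gives a model with a pair that lies in $h(a)$ for all $a\in u$. Take a $\lambda$-saturated elementary extension.

(b) The Boolean operations, converse and the constants are clearly preserved. We have $\mathrm{tp}(x,y)\in Z;Z'$ iff there are $v\in Z$ and $v'\in Z'$ with $(x,y)\in h(a);h(a')$ for all $a\in v$ and $a'\in v'$. By saturation, this holds iff some $z$ has $\mathrm{tp}(x,z)\in Z$ and $\mathrm{tp}(z,y)\in Z'$. ∎

### 3.2 The variety $V_\sigma$

Fix a two-sorted sentence $\sigma$ with extra symbols $R_1,\dots,R_k$. For $0\le i\le k$, write $Q_i(x)$ for $z_i(x,x)$, and put $P=Q_0$. The *trace* of an element $b$ is $\{x\in P:x\mathrel\varepsilon b\}$. Let $\psi$ be the conjunction of the following first-order sentences.

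**(S1)** Some element has no members. For all $b,x$ there is an element whose members are exactly $x$ and the members of $b$.

**(S2)** $P$ is contained in the set of members of some element, but is not equal to the set of members of any element.

**(S3)** For each $0\le i\le k$,
$$\forall f\,\exists c\,\forall x\,\Big(P(x)\to\big(x\mathrel\varepsilon c\leftrightarrow\exists y\,(\langle x,y\rangle\mathrel\varepsilon f\wedge Q_i(y))\big)\Big).$$

**(S4)** For each $1\le i\le k$ and each tuple $\bar v$ of the length required by $R_i$ whose point entries lie in $P$: the truth value of $Q_i(\langle\bar v\rangle)$ is unchanged when a set entry is replaced by an element with the same trace.

**(S5)** The translation of $\sigma$ in which point variables range over $P$, set variables range over all elements, $\in$ becomes $\varepsilon$, and $R_i(\bar v)$ becomes $Q_i(\langle\bar v\rangle)$.

Let $V_\sigma$ be the variety of pairing algebras that satisfy the equation $t_\psi(z_0,\dots,z_k)=0$.

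By (S1), every finite set is the set of members of an element. Saturation therefore gives:

$(*)$ *In a saturated model satisfying (S1), if $|P|\le\kappa$ then every subset of $P$ is a trace.*

**Proposition 5.** $\mathrm{nc}(V_\sigma)=\mathrm m(\sigma)$.

*Proof.* We show that $V_\sigma$ fails to be $\kappa$-canonical iff $\sigma$ has an infinite full model of size at most $\kappa$.

**A failure of canonicity yields a full model.** Suppose that $A\in V_\sigma$, $|A|\le\kappa$ and $A^\delta\notin V_\sigma$. Then $t_\psi(Z_0,\dots,Z_k)\ne\varnothing$ for some $Z_i\subseteq A_+$. Apply Lemma 4 to a point of this set. We obtain a saturated model $M$ in which $\psi$ holds for the predicates
$$Q_i=\{x:\mathrm{tp}(x)\in Z_i\}.$$

*Claim. Every $x_0\in P$ lies in a finite set of the form $[a]$ with $a\in A$.*

Suppose this fails for $x_0$, and let
$$C=\bigcap_{a\in \mathrm{tp}(x_0)}[a]=\{x:\mathrm{tp}(x)=\mathrm{tp}(x_0)\}\subseteq P.$$
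Every finite subintersection is infinite, so $|C|\ge\lambda$ by saturation. The set $Y=\{\mathrm{tp}(y):y\in M\}$ has size at most $2^\kappa$. Choose distinct elements $x_v\in C$ for $v\in Y$, and choose elements $y_v$ with $\mathrm{tp}(y_v)=v$.

By (S1) and saturation there is $f\in M$ such that $\langle x_v,y_v\rangle\mathrel\varepsilon f$ for all $v\in Y$, and
$$\forall x,y,y'\ \big(\langle x,y\rangle\mathrel\varepsilon f\wedge\langle x,y'\rangle\mathrel\varepsilon f\to y=y'\big).$$
Thus $f$ codes a function whose values on $C$ realize every type in $Y$.

Fix $i\le k$, and take $c$ as in (S3) for this $f$ and $i$. Define
$$K^+=\{\mathrm{tp}(y):\exists x\in C\ (\langle x,y\rangle\mathrel\varepsilon f\wedge x\mathrel\varepsilon c)\},$$
$$K^-=\{\mathrm{tp}(y):\exists x\in C\ (\langle x,y\rangle\mathrel\varepsilon f\wedge \neg\, x\mathrel\varepsilon c)\}.$$
Then $K^+\cup K^-=Y$. Since $C\subseteq P$ and $f$ is functional, (S3) gives $K^+\subseteq Z_i$ and $K^-\cap Z_i=\varnothing$.

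Both sets are closed in $A_+$. Indeed, if $v$ lies in the closure of $K^+$, the conditions
$$x\in[a']\ \ (a'\in\mathrm{tp}(x_0)),\qquad y\in[a]\ \ (a\in v),\qquad\langle x,y\rangle\mathrel\varepsilon f,\qquad x\mathrel\varepsilon c$$
on $(x,y)$ are finitely satisfiable. A pair realizing them shows that $v\in K^+$. The argument for $K^-$ is the same.

Disjoint closed subsets of a Stone space are separated by a clopen set. So there is $a_i\in A$ that, as a clopen set, contains $K^+$ and misses $K^-$. It follows that $Q_i=[a_i]$.

Doing this for every $i$ gives $h(t_\psi(a_0,\dots,a_k))=M^2$. This contradicts $A\in V_\sigma$ and proves the Claim.

By the Claim, $|P|\le\kappa$. By (S1) and (S2), $P$ is infinite. By $(*)$, every subset of $P$ is a trace. By (S4), the predicates $Q_1,\dots,Q_k$ induce relations on $P$ and $\mathcal P(P)$. By (S5), these form a full model of $\sigma$.

**A full model yields a failure of canonicity.** Suppose $\sigma$ has a full model on an infinite set $D$ with $|D|\le\kappa$.

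Make $\mathrm{Re}(\omega)$ into a pairing algebra by fixing a pairing bijection and letting $x\mathrel\varepsilon b$ mean that the $x$-th binary digit of $b$ is $1$. The sets of members of elements are exactly the finite sets. So (S1) holds, while (S2) fails for every $P$. Hence $\mathrm{Re}(\omega)\in V_\sigma$.

Take an ultrapower $\omega^*$ in which some element $b_0$ has at least $\kappa$ members, and identify $D$ with a set of members of $b_0$. The corresponding ultrapower of $\mathrm{Re}(\omega)$ belongs to $V_\sigma$. By Łoś's theorem it is a subalgebra of $\mathrm{Re}(\omega^*)$ containing all singleton relations. Let $A$ be its subalgebra generated by the relations $\{(d,d)\}$ for $d\in D$. Then $A\in V_\sigma$ and $|A|\le\kappa$. Extend the model $\omega^*$ of $A$ elementarily to a saturated model $M$.

In $M$, put $P=D$. For $i\ge1$, let $Q_i$ consist of the codes $\langle\bar v\rangle$ such that the point entries of $\bar v$ lie in $D$, and $R_i$ holds once the set entries are replaced by their traces.

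These predicates satisfy $\psi$. Sentence (S1) holds by elementarity, and (S4) holds by definition. Sentences (S3) and (S5) follow from $(*)$. For (S2), the set $D$ is contained in the set of members of $b_0$. It is not itself the set of members of an element, because infinite definable subsets of $M$ have size at least $\lambda$.

For $d\in D$, Lemma 3 shows that the conditions $\pi_jw=d$ and $d\mathrel\varepsilon\pi_jw$ on $w$ define sets of the form $[a]$ with $a\in A$. So membership of $w$ in each of $Q_0,\dots,Q_k$ depends only on $\mathrm{tp}(w)$. Put $Z_i=\{\mathrm{tp}(w):w\in Q_i\}$. Then $(w,w)\in\hat h(Z_i)$ iff $w\in Q_i$. By Lemma 4(b), $\hat h(t_\psi(\bar Z))=M^2$. Hence $t_\psi(\bar Z)\neq0$, and $A^\delta\notin V_\sigma$. ∎

## 4. Reduction to one diamond

We use a simulation in the tradition of [KW, GPV]. A short version suffices, because we need not axiomatize the simulating frames.

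**Proposition 6.** For every variety $V$ of BAOs of finite signature there is a modal logic $L$ with $\mathrm{nc}(L)=\mathrm{nc}(V)$. From a finite axiomatization of $V$ one can compute a single axiom for $L$.

*Proof.* Treat constants as operators of arity $0$. Introduce a main sort, a coordinate sort for each $i\geq 1$ up to the largest arity, and a sort for each operator $f$. Number these sorts $1,\dots,N$, and define variable-free formulas
$$\mu_0=\Box\bot,\qquad\mu_{j+1}=\Diamond\mu_j\wedge\Box\mu_j,\qquad \nu_j=\Diamond\mu_0\wedge\Diamond\mu_j\quad(1\le j\le N).$$
Write $e$, $c_i$ and $d_f$ for the formulas $\nu_j$ of the main, coordinate and operator sorts.

For a modal algebra $B$, let $B^\flat$ be $B{\restriction}e$ with the operators
$$f(b_1,\dots,b_n)=e\wedge\Diamond\Big(d_f\wedge\bigwedge_{i\le n}\Diamond(c_i\wedge\Diamond b_i)\Big).$$
These terms are positive, so (F2) gives $(B^\delta)^\flat\cong(B^\flat)^\delta$.

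The class $\{B:B^\flat\in V\}$ is a variety. It is axiomatized by translating the equations of $V$: replace each variable $z$ by $e\wedge z$, and use the operations of $B^\flat$. Let $L$ be its logic. If $V$ is $\kappa$-canonical, the isomorphism above shows that $L$ is too.

For the converse, it suffices to show that each $A\in V$ is isomorphic to some $B^\flat$ with $|B|\le|A|+\aleph_0$. Let $X=A_+$, with relations $R_f$. Form the topological sum of:

* $X$, for the main sort;
* a copy $X_i$ of $X$, for each coordinate sort;
* a copy $Y_f$ of $X^n$, for each $n$-ary operator $f$;
* isolated points $w_0,\dots,w_N$.

Give this space the following edges:

* $w_{j+1}\to w_j$;
* each point of the $j$-th sort sees $w_0$ and $w_j$;
* $x\in X$ sees $\bar y\in Y_f$ iff $R_f(x,\bar y)$;
* $\bar y\in Y_f$ sees the copy of $y_i$ in $X_i$;
* the copy of $y$ in $X_i$ sees $y\in X$.

The clopen sets are closed under $\Diamond$. For the third kind of edge, this holds because clopen subsets of $X^n$ are finite unions of clopen boxes. The other kinds are given by continuous maps on clopen domains. Let $B$ be the clopen algebra, so that $|B|\le|A|+\aleph_0$.

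By induction, $\mu_j$ defines $\{w_j\}$ for $j\le N$. Hence $\nu_j$ defines the $j$-th sort, and $B^\flat\cong A$. ∎

## 5. Reduction to S4 and to intuitionistic logic

**Proposition 7.** For every modal logic $L=\mathsf K\oplus\Gamma$ there are a logic $\Lambda\supseteq\mathsf{S4}$ and a superintuitionistic logic $J$ with
$$\mathrm{nc}(\Lambda)=\mathrm{nc}(J)=\mathrm{nc}(L).$$
If $\Gamma$ is finite, single axioms for $\Lambda$ and $J$ can be computed from it.

The idea is to spread a frame over infinitely many levels of a poset, indexed by the Rieger–Nishimura ladder. Finitely many axioms control all the levels, and a modal algebra is recovered as their direct limit. Section 5.2 gives the intended meaning of the formulas defined next.

### 5.1 The axioms

Take variables $q_1,\dots,q_4,r_1,\dots,r_4$ that do not occur in $\Gamma$, renaming variables if necessary. Define
$$\mathrm{cmp}(a,b)=\Diamond(a\wedge\Diamond b)\vee\Diamond(b\wedge\Diamond a),$$
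$$\mathrm{Top}=\bigwedge_{i\le4}\Diamond\Box q_i\wedge\bigwedge_{i<j\le4}\neg\Diamond(q_i\wedge q_j),\qquad S=\neg\Diamond\Box q_1\wedge\neg\Diamond\Box q_2,$$
$$E_i=S\wedge r_i\ \ (1\le i\le4),\qquad E_{i+1}=S\wedge\Diamond E_{i-2}\wedge\Diamond E_{i-1}\wedge\neg\Diamond E_i\ \ (i\ge4),$$
$$e_i=\neg S\wedge\Diamond E_i\wedge\neg\Diamond E_{i+1}\ \ (i\ge1).$$
Let $\mathrm{Run}$ be the formula
$$\mathrm{Top}\wedge\bigwedge_{i\le4}\Diamond E_i\wedge\bigwedge_{i<j\le4}\neg\Diamond(E_i\wedge E_j)\wedge\bigwedge_{i\le3}\big(\neg\mathrm{cmp}(E_i,E_{i+1})\wedge\Diamond e_i\big)\wedge\Diamond(E_3\wedge\Diamond E_1).$$
For $n\ge0$ put
$$\iota_np=e_{4n+5}\wedge\Diamond(e_{4n+2}\wedge\Diamond(e_{4n+1}\wedge p)),$$
$$d_np=e_{4n+5}\wedge\Diamond(e_{4n+3}\wedge\Diamond(e_{4n+1}\wedge p)).$$

The *shift* is the substitution $r_i\mapsto E_{i+4}$. Up to equivalence, it sends $E_i,e_i,\iota_n,d_n$ to $E_{i+4},e_{i+4},\iota_{n+1},d_{n+1}$. Let $\mathrm{Run}^+$ be the shift of $\mathrm{Run}$.

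For a formula $\gamma$ of modal depth at most $n$, define $\gamma^{(n)}$ by
$$p^{(0)}=e_1\wedge p,\qquad p^{(n+1)}=\iota_np^{(n)},\qquad \top^{(n)}=e_{4n+1},$$
$$(\neg\gamma)^{(n)}=e_{4n+1}\wedge\neg\gamma^{(n)},\qquad(\gamma\wedge\gamma')^{(n)}=\gamma^{(n)}\wedge\gamma'^{(n)},\qquad(\Diamond\gamma)^{(n+1)}=d_n\gamma^{(n)}.$$

Let $\Lambda$ be the extension of S4 by the following axioms.

**(A1)** $\displaystyle\bigwedge_{i=1}^5\Diamond\Box p_i\to\bigvee_{1\le i<j\le5}\Diamond(p_i\wedge p_j)$.

**(A2)** $\displaystyle\mathrm{Top}\wedge\bigwedge_{i=0}^3\Diamond(S\wedge p_i)\to\bigvee_{i=1}^3\mathrm{cmp}(p_0,p_i)\vee\bigvee_{1\le i<j\le3}\Diamond(p_i\wedge p_j)$.

**(A3)** $\mathrm{Run}\to\mathrm{Run}^+$.

**(A4)** $\mathrm{Run}$ implies each of
$$\Box(e_5\to\iota_0\top),\qquad\Box(\iota_0p\wedge\iota_0p'\to\iota_0(p\wedge p')),$$
$$\Diamond(e_1\wedge p)\to\Diamond\iota_0p,\qquad\Box(\iota_1d_0p\leftrightarrow d_1\iota_0p).$$

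**(A5)** $\mathrm{Run}\to\Box(e_{4n+1}\to\alpha^{(n)})$, for each $\alpha\in\Gamma$, where $n$ is the modal depth of $\alpha$.

Let $J=\{\chi:T\chi\in\Lambda\}$.

Suppose $\Gamma$ is finite. By (F4) and compactness of derivations, there is $\chi\in J$ such that $\mathsf{Grz}\oplus T\chi$ contains the axioms of $\Lambda$. Such a $\chi$ can be found by enumerating proofs. By (F4) again, $J=\mathsf{IPC}+\chi$.

### 5.2 The intended frames

Let $A$ be a nontrivial $L$-algebra, with $A_+=(X,R)$. We define a poset $W$. Its points are

* $s_n$ for $n\le\omega$, forming the *ladder*;
* four points $t,t',\infty,\rho$;
* a copy $X_h=\{x_h:x\in X\}$ of $X$, for each $h\ge1$ not divisible by $4$.

Put $X_h=\varnothing$ when $4$ divides $h$. The order is the reflexive transitive closure of these edges:

1. $s_n\to s_m$ if $m$ is finite and $m+2\le n$.
2. $x_h\to t$; also $x_h\to s_m$ for $m\le h$; also $x_h\to y_k$ for $k\le h-4$.
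3. For $h\equiv1\pmod 4$: $x_{h+1}\to x_h$, $\ x_{h+2}\to x_h$, $\ x_{h+4}\to x_{h+1}$, and $x_{h+4}\to y_{h+2}$ whenever $xRy$.
4. $\infty$ sees $s_\omega$ and every $x_h$, and $\rho$ sees $\infty$ and $t'$.

This poset has no infinite ascending chains. Taking the transitive closure adds no edges between the four pairs of levels in item 3.

Topologize $W$ as follows. The ladder is a clopen sequence converging to $s_\omega$. The point $\infty$ compactifies the topological sum of the $X_h$. The points $t,t',\rho$ are isolated. This is a Stone space, and its clopen algebra $A^\circ$ has size at most $|A|+\aleph_0$.

*The frame $W$ is descriptive.* The order between any two levels is a finite union of composites of the identity, $R$ and the universal relation. So successor sets are closed, and for clopen $Z$ each $\Diamond Z\cap X_h$ is clopen. It remains to check the two limit points.

If $Z\subseteq\{\rho,t'\}$, then $\Diamond Z$ misses $\infty$ and all the $X_h$. Otherwise $Z$, being open, contains $t$, some $s_n$ with $n$ finite, or some $x_h$. Then $\Diamond Z$ contains $\infty$ and all but finitely many levels. Similarly, $\Diamond Z$ either misses the ladder or contains $s_\omega$ and almost all $s_n$. So $\Diamond Z$ is clopen.

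*Evaluating the axioms.* Consider an arbitrary valuation on $W$. The maximal points are $s_0,s_1,t,t'$, so (A1) holds.

The formula $\mathrm{Top}$ can hold only at $\rho$, the only point that sees all four maximal points. Suppose it does hold there. Each upset $\Box q_i$ then contains exactly one maximal point. So $S$ consists of the points that see neither of two specified maximal points.

If these two points are $t,t'$, then $S$ is the ladder. Otherwise $S$ is contained in $\{s_0,s_1,s_2,t,t'\}$ and omits the two specified points, so $|S|\le3$. The incomparable pairs in the ladder are exactly the pairs $\{s_n,s_{n+1}\}$ with $n$ finite. In both cases, each point of $S$ is incomparable with at most two points of $S$. This gives (A2).

Now suppose $\mathrm{Run}$ holds at $\rho$. Then $|S|\ge4$, so $S$ is the ladder. The sets $E_1,\dots,E_4$ are disjoint and nonempty, and each point of $E_i$ is incomparable with each point of $E_{i+1}$ for $i\le3$. They are therefore consecutive singletons. The last conjunct of $\mathrm{Run}$ fixes their direction, so $E_i=\{s_{k+i}\}$ for some $k\ge-1$.

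The recursion extends this equality to all $i$. Hence $e_i=X_{k+i}$ for all $i$. Since $e_1,e_2,e_3$ are nonempty, $4$ divides $k$.

Identify each nonempty level with $X$. Then $\iota_n$ is the identity map on $\mathcal P(X)$, and $d_n$ is the diamond of $(X,R)$. So (A3) and (A4) hold. Moreover, $\alpha^{(n)}$ is a copy of the value of $\alpha$ in $(X,R)$ under the valuation read off on $X_{k+1}$.

There is a valuation of the $q_i,r_i$ that makes $\mathrm{Run}$ true, and clopen subsets of $W$ meet each level in a member of $A$. We conclude:

$(**)$ *$A^\circ$ validates $\Lambda$. If the Kripke frame $W$ validates $\Lambda$, then $A_+$ validates $L$.*

### 5.3 If $L$ is $\kappa$-canonical, so is $\Lambda$

Let $B$ be a $\Lambda$-algebra with $|B|\le\kappa$. Fix $w\in B_+$ and an arbitrary valuation on $B_+$. We show that every axiom holds at $w$. By (F1) we may pass to a quotient of $B$ and assume that $w$ sees every point.

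Axiom (A1) is Sahlqvist, so it is valid in $B_+$. Hence there are at most four final clusters. For the other axioms we may assume that $\mathrm{Top}$ holds at $w$.

*Step 1: the $q_i$ may be taken clopen.* The four disjoint nonempty upsets $\Box q_i$ each contain exactly one final cluster $C_i$. It follows that $\Diamond\Box q_i=\Diamond C_i$. Replace the values of the $q_i$ by pairwise disjoint clopen neighbourhoods of the closed sets $C_i$. Then $\mathrm{Top}$ still holds at $w$, and $S$ is unchanged. So the truth values of the axioms at $w$ are unchanged.

Now (A2) is an inequality between positive terms in the $p_i$, with constants from $B$. By (F2) it holds for all values of the $p_i$. Taking singletons shows that each point of $S$ is incomparable with at most two points of $S$.

For (A3)–(A5) we may assume that $\mathrm{Run}$ holds at $w$.

*Step 2: the $r_i$ may be taken clopen.* For $y\in S$, the set of points of $S$ incomparable with $y$ is open by (F1), and finite by Step 1. So all its subsets are clopen. By $\mathrm{Run}$, each of $E_1,\dots,E_4$ is contained in such a set. Replacing $r_i$ by $E_i$ changes none of the axioms' truth values.

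All the $E_i$ and $e_i$ now belong to $B$. So (A3) holds at $w$, because it is valid in $B$. The four parts of (A4) amount to inequalities between positive terms, so they hold by (F2).

*Step 3: axiom (A5).* By repeated use of (A3), all iterated shifts of $\mathrm{Run}$ hold at $w$. Put $A_n=B{\restriction}e_{4n+1}$. The shifts of (A4) say that each $\iota_n:A_n\to A_{n+1}$ is a Boolean embedding and that $\iota_{n+1}d_n=d_{n+1}\iota_n$. Each $d_n:A_n\to A_{n+1}$ preserves finite joins.

Let $A$ be the direct limit of the $A_n$ along the $\iota_n$, with embeddings $j_n:A_n\to A$. Then $|A|\le\kappa$, and $A$ has a well-defined operator $\Diamond$ such that
$$j_{n+1}\iota_n=j_n,\qquad j_{n+1}d_n=\Diamond j_n.\tag{1}$$
By induction on $\gamma$, for tuples $\bar a$ from $A_0$,
$$j_n\big(\gamma^{(n)}(\bar a)\big)=\gamma^A(j_0\bar a).\tag{2}$$
The $k$-fold shift of (2) holds for tuples from $A_k$. Every finite tuple of $A$ comes from some $A_k$. So the shifts of (A5), which are valid in $B$, show that $A$ validates $\Gamma$. Since $L$ is $\kappa$-canonical, $A^\delta$ validates $\Gamma$.

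By (F2), the maps $j_n^\delta:\mathcal P(e_{4n+1})\to A^\delta$ are Boolean embeddings. They satisfy (1), with $\iota_n$ and $d_n$ now evaluated in $B^\delta$. Hence they also satisfy (2). For $\alpha\in\Gamma$ of depth $n$ and arbitrary subsets $\bar Z$ of $e_1$, this gives
$$j_n^\delta\big(\alpha^{(n)}(\bar Z)\big)=\alpha^{A^\delta}(j_0^\delta\bar Z)=1 .$$
Since $j_n^\delta$ is injective, $\alpha^{(n)}(\bar Z)=e_{4n+1}$. The variables of $\alpha$ enter $\alpha^{(n)}$ only through their intersections with $e_1$. Therefore (A5) holds at $w$.

### 5.4 Completing the proof of Proposition 7

*If $\Lambda$ is $\kappa$-canonical, so is $J$.* Let $H$ be a $J$-algebra with $|H|\le\kappa$. By (F3) and (F4), the clopen algebra of its prime filter space validates $\mathsf{Grz}\oplus T[J]\supseteq\Lambda$. This algebra has size at most $\kappa$. So its ultrafilter frame, which is the prime filter poset of $H$, validates $\Lambda$ and hence $J$.

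*If $J$ is $\kappa$-canonical, so is $L$.* Let $A$ be a nontrivial $L$-algebra with $|A|\le\kappa$, and form $W$. By $(**)$ and (F3), its clopen upsets form a $J$-algebra of size at most $\kappa$ whose prime filter poset is $W$. So $W$ validates $T[J]$. It also validates $\mathsf{Grz}$, and hence $\Lambda$ by (F4). By $(**)$, $A_+$ validates $L$.

Together with Section 5.3, this proves Proposition 7. ∎

## 6. Proofs of the main theorems

### Proof of Theorem 1

Part (a) follows from Propositions 5, 6 and 7.

For (b), let $\sigma$ say first that the points form an $L$-algebra $A$. Its ultrafilters (or prime filters) and their accessibility relation are definable on the set sort. Add a unary predicate on sets for each propositional variable in the axioms. Let $\sigma$ also say that these predicates form a valuation, upward closed in the intuitionistic case, that refutes an axiom of $L$.

The full models of $\sigma$ are then the $L$-algebras $A$ together with a witness that $A^\delta\not\models L$. Such an $A$ is infinite, since finite algebras are their own canonical extensions. So $\mathrm m(\sigma)=\mathrm{nc}(L)$. ∎

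### Proof of Theorem 2

We use two standard computable translations.

**(T1)** A second-order sentence $\tau$ yields a two-sorted sentence that has a full model of size $\kappa$ iff $\tau$ has a model of size at most $\kappa$. Add a pairing function on points, use it to code relations as sets, and say that $\tau$ holds on a nonempty subset.

**(T2)** A two-sorted sentence yields a second-order sentence whose models are its infinite full models, up to isomorphism. Say that there are infinitely many points, and that each set of points is represented exactly once in the set sort.

**Item 1.** Apply (T1) to "the domain is uncountable", and then apply Theorem 1(a).

**Item 2.** The cardinal in question is the supremum of the values $\mathrm{nc}(L)\ne\infty$. For finitely axiomatizable logics this is $\ell$, by Theorem 1, (T1) and (T2).

Let $L$ be any noncanonical logic, and fix a theorem of $L$ that fails in the canonical extension of some $L$-algebra. As in Theorem 1(b) and (T2), a satisfiable countable second-order theory describes such an algebra. Hence $\mathrm{nc}(L)\le\ell_\omega$.

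Conversely, let $\Theta$ be a satisfiable countable second-order theory, and let $g\subseteq\omega$ be its set of Gödel numbers. Take a two-sorted sentence $\sigma$ saying that:

* the points, with a binary relation, form a limit level of the cumulative hierarchy above level $\omega$;
* predicates $N$ and $\mathrm{Suc}$ denote its natural numbers and their successor relation, and $U\subseteq N$;
* it contains a structure satisfying every second-order sentence whose number lies in $U$.

Such levels compute second-order satisfaction correctly. So $\sigma$ has a full model with $U=g$, and every such model is at least as large as some model of $\Theta$.

Modify Section 3 as follows. Add constants $\mathsf s,\mathsf u$, interpreted in $\mathrm{Re}(\omega)$ as the successor relation and $\{(n,n):n\in g\}$. Add as axioms all variable-free equations true in $\mathrm{Re}(\omega)$. These pass to canonical extensions. Add to $\psi$ that the zero of $N$ has no $\mathsf s$-predecessor, that $\mathrm{Suc}\subseteq\mathsf s$, and that $U(x)\leftrightarrow\mathsf u(x,x)$ for $x\in N$. Call the resulting variety $V$.

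By Lemma 3, every model of a member of $V$ is elementarily equivalent to $\omega$ in the language of the constants. So the first half of the proof of Proposition 5 produces a full model with $U=g$.

The second half applies to any full model with $U=g$. Take $b_0=2^\nu-1$, where $\nu\in\omega^*$ has at least $\kappa$ nonstandard predecessors. Place $D$ among the members of $b_0$ so that $N$ is identified with the standard numbers.

Thus $\mathrm{nc}(V)$ is the least size of a full model with $U=g$. Propositions 6 and 7 transfer this value to each of the three classes of logics. As $\Theta$ was arbitrary, the supremum is $\ell_\omega$.

**Item 3.** By (T1) and Theorem 1(a), a second-order sentence $\tau$ is valid iff the logic computed from $\neg\tau$ is canonical. Theorem 1(b) and (T2) give the reverse reduction.

By Theorem 1, failure of $\aleph_0$-canonicity is many-one equivalent to the problem "$\sigma$ has a full model on $\omega$". This problem is $\Sigma^2_1$: existentially quantify the relations and a satisfaction relation for them. It is $\Sigma^2_1$-hard because $\sigma$ can combine the second-order Peano axioms with any sentence of second-order arithmetic that has extra predicates on sets.

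**Item 4.** Let $\sigma$ say that the points form the standard model of arithmetic, and that the sets carry a linear order in which each element has countably many predecessors. Countable families of sets are coded by single sets using pairing. This sentence has a full model iff CH holds.

Similarly, a two-sorted sentence can say that a predicate on sets is a countably complete nonprincipal ultrafilter on the points. It has an infinite full model iff a measurable cardinal exists. Apply Theorem 1(a) to both sentences.

**Item 5.** Suppose a finitely axiomatized logic $L$ is determined by the models of a first-order theory. That theory entails the standard translations of the axioms, with propositional variables read as unary predicates. By compactness, some finite part $\theta$ of the theory does so too (compare [Ta]). The models of $\theta$ validate $L$ and include the original class, so they also determine $L$.

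Thus $L$ is elementarily determined iff there is a first-order sentence $\theta$ in the language of frames such that, for all formulas $\gamma$,
$$\gamma\in L\iff\theta\vdash\forall x\,\mathrm{ST}_x(\gamma).$$
For superintuitionistic logics, use $T\gamma$ and include the poset axioms in $\theta$.

This is an arithmetical condition on the axioms of $L$. It implies canonicity, by Fine's theorem and its superintuitionistic version [F; CZ, Chapter 10]. By item 3, canonicity is not arithmetical. Hence some finitely axiomatizable canonical logic does not satisfy the condition. ∎

### Lattice expansions

An inequality in the sense of [CP] is *canonical* if its validity passes from every normal lattice expansion to its canonical extension.

**Corollary 8.** Consider a finite signature of normal lattice expansions containing a join-preserving unary connective $\Diamond$ and a unary connective $\lhd$ that turns meets into joins, such as the signatures DML and LML of [CP]. The set of canonical inequalities in this signature is many-one equivalent to second-order validity.

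*Proof.* Given a modal formula $\varphi$, finitely many inequalities $s_i\le t_i$ express that:

* the lattice is distributive and $\lhd$ is Boolean complement;
* the connectives other than $\Diamond$ and $\lhd$ are constantly $\bot$ or $\top$, according to their kind;
* $\varphi$ is valid.

With fresh variables $z_i$, these are jointly equivalent to the single inequality
$$\bigvee_i(s_i\wedge z_i)\le\bigvee_i(t_i\wedge z_i).$$
On its models, the lattice-theoretic canonical extension agrees with the Boolean one. So the inequality is canonical iff $\mathsf K\oplus\varphi$ is, and Theorem 2(3) gives hardness.

Conversely, the canonical extension of a lattice is characterized by completeness, density and compactness. These properties and the extended operations are second-order definable. Noncanonicity of a given inequality is therefore equivalent to satisfiability of a second-order sentence computable from it. ∎

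## References

[BRV] P. Blackburn, M. de Rijke, Y. Venema, *Modal Logic*, Cambridge University Press, 2001.

[CC] A. Chagrov, L. Chagrova, The truth about algorithmic problems in correspondence theory, *Advances in Modal Logic* 6, 2006.

[CZ] A. Chagrov, M. Zakharyaschev, *Modal Logic*, Oxford University Press, 1997.

[CP] W. Conradie, A. Palmigiano, Algorithmic correspondence and canonicity for non-distributive logics, arXiv preprint, 2016; *Ann. Pure Appl. Logic* 170 (2019).

[F] K. Fine, Some connections between elementary and modal logic, *Proceedings of the Third Scandinavian Logic Symposium*, North-Holland, 1975.

[G] R. Goldblatt, Fine's theorem on first-order complete modal logics, arXiv:1604.02196.

[GH] R. Goldblatt, I. Hodkinson, Canonicity in power and modal logics of finite achronal width, arXiv:2207.12596.

[GHV1] R. Goldblatt, I. Hodkinson, Y. Venema, Erdős graphs resolve Fine's canonicity problem, *Bull. Symbolic Logic* 10 (2004).

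[GHV2] R. Goldblatt, I. Hodkinson, Y. Venema, On canonical modal logics that are not elementarily determined, *Logique et Analyse* 181 (2003).

[GPV] G. Goguadze, C. Piazza, Y. Venema, Simulating polyadic modal logics by monadic ones, *J. Symbolic Logic* 68 (2003).

[JT] B. Jónsson, A. Tarski, Boolean algebras with operators I, II, *Amer. J. Math.* 73 (1951) and 74 (1952).

[KW] M. Kracht, F. Wolter, Normal monomodal logics can simulate all others, *J. Symbolic Logic* 64 (1999).

[N] E. Nelson, Internal set theory: a new approach to nonstandard analysis, *Bull. Amer. Math. Soc.* 83 (1977).

[Ta] T. Takahashi, Elementary modal logics and circuit complexity, arXiv:2609.10872.

[TG] A. Tarski, S. Givant, *A Formalization of Set Theory without Variables*, American Mathematical Society, 1987.

[Th] S. K. Thomason, Reduction of second-order logic to modal logic, *Z. Math. Logik Grundlagen Math.* 21 (1975).

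[V] J. Väänänen, Second-order logic and foundations of mathematics, *Bull. Symbolic Logic* 7 (2001).
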